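\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{\bf Theorem}[subsection]
\newtheorem{prop}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{cor}[theorem]{\bf Corollary}
\newtheorem{definition}[theorem]{\bf Definition}
\newtheorem*{theorem*}{\bf Theorem}

\theoremstyle{remark}
\newtheorem{example}[theorem]{\bf Example}
\newtheorem{rem}[theorem]{\bf Remark}

\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sy}{\mathbb S}
\newcommand{\B}{\mathfrak B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Sym}{\operatorname{Sym}}
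\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Hur}{\operatorname{Hur}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Monodromy of Prehomogeneous Vector Spaces]{Monodromy of reductive Prehomogeneous Vector Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\parindent=0pt
\parskip=3pt

\begin{abstract}
Let $(G,V)$ be a prehomogeneous vector space, where $G$ is a connected reductive group over $\C$. We assume neither irreducibility nor regularity. Let $\Gamma$ be the group of components of a generic isotropy subgroup. We first prove that the Nichols algebra defined by the local monodromies along the singular set is finite dimensional. We deduce that the fundamental group of the open orbit is a central product of groups described by Dynkin diagrams. Finally we show that the groups $\Gamma/Z(\Gamma)$ which occur are exactly the products $(\Z/2)^{2a}\times\Sy_3^{\,b}\times\Sy_4^{\,c}\times\Sy_5^{\,e}$.
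\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
A prehomogeneous vector space (a $PV$ for short) is a finite dimensional rational representation $(G,V)$ of a complex algebraic group with an open orbit $\Omega$. We call it reductive if $G$ is connected and reductive. General references are \cite{SK} and \cite{Kimura}.

Let $H$ be the isotropy subgroup of a point of $\Omega$, and let $\Gamma=H/H^\circ$. This finite group determines what the $PV$ can parametrize. Over a number field, each generic rational orbit gives a $\Gamma$-torsor, and the zeta function of the $PV$ is a sum over these torsors (\cite{WY}, \cite{Saito}). For irreducible $PV$'s, $\Gamma$ can be read from the classification of Sato and Kimura. The symmetric groups $\Sy_3$, $\Sy_4$, $\Sy_5$ occur for three spaces whose relative invariants have degrees $4$, $12$, $40$. These are the spaces which parametrize fields and rings of degree $3$, $4$, $5$ (\cite{WY}, \cite{Bhargava}).

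\subsection{}
Reducible $PV$'s are not classified, and they include wild families, such as those coming from quivers. Rubenthaler \cite{Rub} has shown that a regular reductive $PV$ is built from quasi-irreducible ones, by passing to successive isotropy subgroups. These subgroups are in general disconnected, and the decomposition does not say how the component groups of the successive steps are glued together. One could therefore hope to obtain new Galois groups from reducible $PV$'s. For non reductive $G$ this does happen: two steps already give all dihedral groups (Example \ref{ex-dihedral}).

We show that for reductive $G$ the gluing is very rigid. In particular we obtain the following answer, where $Z(\Gamma)$ denotes the center of $\Gamma$.

\begin{theorem*}
A finite group is isomorphic to $\Gamma/Z(\Gamma)$ for some reductive $PV$ if and only if it is of the form
$$(\Z/2)^{2a}\times\Sy_3^{\,b}\times\Sy_4^{\,c}\times\Sy_5^{\,e},\qquad a,b,c,e\geq0.$$
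\end{theorem*}

Thus not only $\Sy_n$ for $n\geq6$, but also solvable groups such as the alternating group on four letters, the dihedral group of order $10$ or $\Sy_3\wr\Sy_2$, are never quotients of $\Gamma$.

The rigidity comes from a finiteness theorem, whose proof uses no classification: {\it every reductive $PV$ gives rise to a finite dimensional Nichols algebra}. For the three spaces above this is the Nichols algebra of the transpositions of $\Sy_3$, $\Sy_4$, $\Sy_5$. It is known to be finite dimensional, with top degree $4$, $12$, $40$ (see \cite{FK}, \cite{Ven}; the last case rests on computer calculations). It has recently been shown to be infinite dimensional for $\Sy_n$, $n\geq6$ \cite{AAHLRV}. Chang \cite[\S1.2]{Chang} pointed out that there was no explanation for this parallel between $PV$'s and Nichols algebras. Our theorem gives one.

\subsection{}
The paper is organized as follows.

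In section 2 we define the meridians of a $PV$ and its Nichols algebra.

In section 3 we prove the finiteness theorem (Theorem \ref{th-finite}). We write the quantum symmetrizer as an intersection matrix on a Hurwitz space. We then lift the cycles to a manifold of sections of bundles over $\PP^1$, where the relevant cohomology vanishes by Serre duality.

In section 4 we attach to the $PV$ a graph whose vertices are the fundamental relative invariants. We prove that its connected components are simply laced Dynkin diagrams, and that $\pi_1(\Omega)$ decomposes accordingly (Theorem \ref{th-decomposition}). The theorem stated above follows (Theorem \ref{th-gamma}). Every type of component in our list is realized, except possibly the types $D$ and $E$. We leave these open; they do not affect Theorem \ref{th-gamma}.

\subsection{}
Several ideas are borrowed. The topological meaning of the quantum symmetrizer goes back to Schechtman and Varchenko \cite{SV}, and the relation between Nichols algebras and Hurwitz spaces is due to \cite{ETW} and \cite{KS}. Our spaces of sections are spaces of quasimaps in the sense of \cite{CKM}. For the three spaces above, Chang \cite{Chang} used quasimaps to compactify Hurwitz spaces and to relate Igusa zeta functions to the cohomology of Nichols algebras. Our vanishing argument is a geometric form of the stationary phase and Poisson summation argument for twisted zeta functions of $PV$'s (see \cite{CH} and its appendix by F.~Sato). An induction on irreducible quotients like that of Lemma \ref{lemma-devissage} appears in \cite{BGM}. Finally, section 4 depends on the classifications of Sato--Kimura \cite{SK} and Heckenberger--Vendramin \cite{HV1}, \cite{HV2}.

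\section{The Nichols algebra of a reductive PV}

\subsection{Meridians}
From now on $(G,V)$ is a reductive $PV$, and $H$ is the isotropy subgroup of a fixed point $x_0\in\Omega$. Let $f_1,\dots,f_r$ be the fundamental relative invariants. Denote by $\chi_i$ the character of $f_i$, by $d_i$ its degree and by $S_i$ its zero set. Put
$$f=f_1\cdots f_r,\qquad d=d_1+\dots+d_r,\qquad S=S_1\cup\dots\cup S_r .$$
The complement of $\Omega$ in $V\setminus S$ has codimension at least $2$. Hence
$$\pi:=\pi_1(\Omega)=\pi_1(V\setminus S).$$
If $r=0$, then $\pi$ and $\Gamma$ are trivial, so we suppose $r\geq1$.

A {\it meridian} of $S_i$ is the class in $\pi$ of a loop which turns once, positively, around a small disc meeting $S$ transversally at a single smooth point of $S$, lying on $S_i$. As for any hypersurface in an affine space, the meridians of $S_i$ form one conjugacy class $\cC_i$, these classes generate $\pi$, and they give a basis of $\pi/[\pi,\pi]=\Z^r$.

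The Galois covering $G/H^\circ\to\Omega$ has group $\Gamma$. It extends to a covering $\widetilde V\to V\setminus S$, on which $G$ acts. Its monodromy is a surjection $\pi\to\Gamma$, and we denote by $C_i$ the image of $\cC_i$.

\begin{lemma}\label{lemma-central}
The kernel of $\pi\to\Gamma$ is central, and $[\pi,\pi]$ is finite. After replacing $G$ by a finite covering, the maps $\cC_i\to C_i$ are bijective.
\end{lemma}

\begin{proof}
The kernel is the image $Z_0$ of $\pi_1(G)$ in $\pi_1(G/H)$, which is central. So the center of $\pi$ has finite index, and $[\pi,\pi]$ is finite by Schur's theorem. Choose $m\geq1$ such that $Z_0^m$ is torsion free, and replace $G$ by the covering whose fundamental group is $m\,\pi_1(G)$. Then $[\pi,\pi]$ injects into $\Gamma$. Since two conjugate elements differ by a commutator, each $\cC_i$ injects too.
\end{proof}

The next lemma is classical. It is the only use of reductivity in the proof of the finiteness theorem.

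\begin{lemma}\label{lemma-dual}
There is a relative invariant $f_i^*$ on $V^*$, of degree $d_i$ and character $\chi_i^{-1}$, such that $f_i^*\big(d\log f(x)\big)\neq0$ for all $x\in V\setminus S$.
\end{lemma}

\begin{proof}
Take coordinates in which a maximal compact subgroup of $G$ is unitary, and the dual coordinates on $V^*$. Conjugating the coefficients of $f_i$ gives a relative invariant $f_i^*$ of character $\chi_i^{-1}$. Let $f^*=\prod f_i^*$. The function $f^*(d\log f(x))f(x)$ is $G$-invariant, hence constant. At a point $x$ of the unit sphere where $|f|$ is maximal we have $d\log f(x)=d\cdot\bar x$. So the constant is $d^d|f(x)|^2\neq0$.
\end{proof}

\subsection{The Nichols algebra}
Let $X$ be the disjoint union of $C_1,\dots,C_r$. The elements of the $i$-th part are said to have {\it colour} $i$. A {\it word} is an element of some $X^N$. It has a {\it multidegree} $n\in\N^r$, which counts its letters of each colour, and a {\it product} in $\Gamma$.

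The braid group on $N$ strands acts on $X^N$. Its $k$-th generator replaces the letters $(g,h)$ in positions $k,k+1$ by $(ghg^{-1},g)$, where $ghg^{-1}$ has the colour of $h$. This action preserves the multidegree and the product. For $\sigma\in\Sy_N$, let $T_\sigma$ be the action of the positive braid given by a reduced expression of $\sigma$. The {\it quantum symmetrizer} is the endomorphism
$$\mathfrak S_N=\sum_{\sigma\in\Sy_N}\sgn(\sigma)\,T_\sigma$$
of the vector space $\C X^N$ with basis $X^N$.

\begin{definition}
The Nichols algebra of $(G,V)$ is
$$\B=\bigoplus_{N\geq0}\C X^N/\ker\mathfrak S_N ,$$
with the product given by concatenation of words.
\end{definition}

This is the usual Nichols algebra of the vector space $\C X$ with braiding $c(g\otimes h)=-\,ghg^{-1}\otimes g$ (see \cite{HS}). If $\Gamma$ is abelian, it is an exterior algebra. For most finite groups with given conjugacy classes, it is infinite dimensional.

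\section{The finiteness theorem}

\subsection{Statement}

\begin{theorem}\label{th-finite}
Let $(G,V)$ be a reductive $PV$.

{\rm 1)} Let $n\in\N^r$ satisfy $n_i>d_i$ for at least one $i$. Then every word of multidegree $n$ and product $1$ is zero in $\B$.

{\rm 2)} The algebra $\B$ is finite dimensional. It vanishes in all degrees $\geq|\Gamma|(d+1)$.

{\rm 3)} If $Z(\Gamma)=\{1\}$, the top degree of $\B$ is at most $d$.
\end{theorem}

We fix $n\in\N^r\setminus\{0\}$ and put $N=\sum n_i$. Let $\cW$ be the set of words of multidegree $n$ and product $1$. For an effective divisor $D=\{z_1,\dots,z_N\}\in\Sym^N\C$ we put
$$p(D)=z_1^2+\dots+z_N^2 .$$

\subsection{The symmetrizer as an intersection matrix}
Let $\Conf\subset\Sym^N\C$ be the open set of reduced divisors. The Hurwitz space $\Hur$ is the finite covering of $\Conf$ whose points over $D$ are the isomorphism classes of the following data:

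-- a colouring of $D$, with $n_i$ points of colour $i$;

-- a principal $\Gamma$-covering of $\PP^1\setminus D$, whose local monodromy at each point of colour $i$ lies in $C_i$;

-- a point of this covering over $\infty$.

Take $D_0=\{k+\sqrt{-1}\,k:1\leq k\leq N\}$ as base point. The standard generators of $\pi_1(\PP^1\setminus D_0)$ identify the fibre over $D_0$ with $\cW$, and the braid group $\pi_1(\Conf)$ acts on it as in section 2.2.

Consider in $\Conf$ the two submanifolds
$$M=\big\{\{z_1,\dots,z_N\}:\Re z_k=k\big\},\qquad M'=\big\{\{z_1,\dots,z_N\}:\Im z_k=k\big\}.$$
They contain $D_0$, they are diffeomorphic to $\mathbb R^N$, and they are closed in $\Sym^N\C$. For $v,w\in\cW$, let $M_v\subset\Hur$ be the lift of $M$ through $v$, and let $M'_w$ be the lift of $M'$ through $w$.

\begin{lemma}\label{lemma-intersection}
Up to a global sign and a transposition, the matrix of intersection numbers $(M_v\cdot M'_w)_{v,w\in\cW}$ is the matrix of $\mathfrak S_N$ on $\C\cW$.
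\end{lemma}

\begin{proof}
The manifolds $M$ and $M'$ meet transversally, at the $N!$ divisors $D_\sigma=\{k+\sqrt{-1}\,\sigma(k)\}$. Orient $M$ by the coordinates $\Im z_k$ and $M'$ by the coordinates $\Re z_k$. At $D_\sigma$ the two numberings of the points differ by $\sigma$. So the sign of the intersection is $\sgn(\sigma)$, up to a global sign.

Let $\beta_\sigma$ be the loop which goes linearly from $D_0$ to $D_\sigma$ in $M$, and returns linearly to $D_0$ in $M'$. The lifts $M_v$ and $M'_w$ meet over $D_\sigma$ if and only if $\beta_\sigma$ takes $v$ to $w$. Project the braid $\beta_\sigma$ to the real axis. The first half has no crossing. In the second half, the point of height $\sigma(k)$ moves horizontally from abscissa $k$ to abscissa $\sigma(k)$. Two strands cross at most once, and when they do, the higher one passes from left to right. Hence all crossings have the same sign. So, according to the orientation convention, the $\beta_\sigma$ are either the braids $T_\sigma$ or their inverses. Since each $T_\sigma$ is a permutation matrix, passing to the inverses transposes $\mathfrak S_N$.
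\end{proof}

\subsection{Sections over the projective line}
Let $P$ be a holomorphic principal $G$-bundle on $\PP^1$. We denote by $V_P$, $\ad P$ and $\chi_i(P)$ the associated bundles. If $x$ is a section of $V_P$, then $f_i(x)$ is a section of the line bundle $\chi_i(P)$.

By a {\it complete family} we mean a holomorphic family $(P_\tau)_{\tau\in\cT}$, parametrized by a complex manifold, such that for every $\tau$:

-- $\deg\chi_i(P_\tau)=n_i$ for all $i$;

-- the Kodaira--Spencer map $T_\tau\cT\to H^1(\PP^1,\ad P_\tau)$ is surjective.

Given such a family, let $\cQ$ be the analytic space of triples $(\tau,x,y)$, where $x$ is a section of $V_{P_\tau}$ with $x(\infty)\in\Omega$, and $y$ is a point of the bundle $\widetilde V_{P_\tau}$ over $x(\infty)$. The divisor of $f(x)$ defines a holomorphic map
$$\delta:\cQ\longrightarrow\Sym^N\C .$$
Put $\cQ^\circ=\delta^{-1}(\Conf)$. For a point of $\cQ^\circ$, each zero of $f(x)$ is a simple zero of exactly one $f_i(x)$. There, in a local trivialization, $x$ meets $S$ transversally at a smooth point lying on $S_i$. Hence the pull-back of $\widetilde V_{P_\tau}$ by $x$, marked by $y$, is a point of $\Hur$. We obtain a continuous map
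$$h:\cQ^\circ\longrightarrow\Hur$$
over $\Conf$.

\begin{lemma}\label{lemma-smooth}
The space $\cQ$ is a complex manifold.
\end{lemma}

\begin{proof}
Locally on $\cT$, the cohomology of $V_{P_\tau}$ is computed by a morphism of holomorphic vector bundles $\partial:E^0\to E^1$. Thus $\cQ$ is a covering of an open subset of the zero set of $(\tau,x)\mapsto\partial_\tau x$. The image of the differential of this map contains the image of $\partial_\tau$. Modulo the latter, the differential is, up to sign, the composition
$$T_\tau\cT\longrightarrow H^1(\ad P_\tau)\longrightarrow H^1(V_{P_\tau}),$$
where the second arrow is induced by $a\mapsto a\cdot x$. The first arrow is onto by hypothesis. Since $x(\infty)\in\Omega$, the morphism $\ad P_\tau\to V_{P_\tau}$ is onto at $\infty$, so its cokernel is a torsion sheaf. As the base is a curve, the second arrow is onto as well. The implicit function theorem applies.
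\end{proof}

\begin{prop}\label{prop-vanishing}
Suppose that $n_i>d_i$ for some $i$. For a real number $b$, let $\cQ_{>b}$ be the open subset of $\cQ$ where $\Re(p\circ\delta)>b$. Then
$$H^*(\cQ,\cQ_{>b};\Q)=0 .$$
\end{prop}

\begin{proof}
Let $Y=\cQ\setminus\cQ_{>b}$. By Lemma \ref{lemma-smooth} and Poincar\'e duality, it is enough to prove that $H^*_c(Y;\Q)=0$. Consider the map which sends $(\tau,x,y)$ to the triple formed by $\tau$, the first order jet of $x$ at $\infty$, and $y$. By the Leray spectral sequence with compact supports, it is enough to prove that $H^*_c(Y\cap A;\Q)=0$ for every non empty fibre $A\subset\cQ$ of this map.

Such a fibre is an affine space under $W=H^0(V_P(-2\infty))$, where $P=P_\tau$. Let $t$ be the coordinate on $\C$, put $u=1/t$, and trivialize $P$ near $\infty$. Take $x\in A$ and $x'=x+u^2a(u)\in A$, and put $\eta=d\log f(x(\infty))\in V^*$. On the one hand
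$$\log\frac{f(x')}{f(x)}=\langle\eta,a(0)\rangle\,u^2+O(u^3).$$
On the other hand $f(x')/f(x)=\prod_k(1-z'_ku)/\prod_k(1-z_ku)$, where $z_k$ and $z'_k$ are the zeros of $f(x)$ and $f(x')$. Comparing the coefficients of $u^2$, we get
\begin{equation}\label{eq-affine}
p(\delta(x'))=p(\delta(x))-2\langle\eta,a(0)\rangle .
\end{equation}
So $p\circ\delta$ is an affine function on $A$.

Suppose that it is constant. Then $\eta$, viewed as a linear form on the fibre of $V_P(-2\infty)$ at $\infty$, kills the image of $W$. By the exact sequence
$$W\longrightarrow V_P(-2\infty)|_\infty\longrightarrow H^1(V_P(-3\infty)),$$
it comes from a linear form on $H^1(V_P(-3\infty))$. By Serre duality, there is a section $\xi$ of
$$V_P^*\otimes K_{\PP^1}(3\infty)\simeq V_P^*\otimes\cO(1)$$
whose value at $\infty$ is $\eta$, up to a non zero scalar. Then $f_i^*(\xi)$ is a section of $\chi_i(P)^{-1}\otimes\cO(d_i)\simeq\cO(d_i-n_i)$. By Lemma \ref{lemma-dual} it is non zero at $\infty$. Hence $n_i\leq d_i$ for every $i$, contrary to the hypothesis.

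Therefore $p\circ\delta$ is a non constant affine function on $A$, and $Y\cap A$ is a closed real half-space. Its cohomology with compact supports is zero.
\end{proof}

It remains to lift the cycles $M'_w$ to $\cQ$. For $R>0$, let $I\subset M'$ be the compact cube defined by $|\Re z_k|\leq R$ for all $k$.

\begin{lemma}\label{lemma-lift}
Let $w\in\cW$. There exist a complete family and a continuous map $\ell:I\to\cQ^\circ$ such that $h\circ\ell$ is the lift of $I$ to $M'_w$.
\end{lemma}

\begin{proof}
We may suppose that $D_0\in I$. Let $U\subset\C^N$ be the convex open set defined by $|\Im z_k-k|<1/3$ and $|\Re z_k|<R+1$. We view $I$ as a subset of $U$.

{\it First step: a family of bundles with sections.} Write $w=(g_1,\dots,g_N)$. Choose lifts $h_k\in H$ of the $g_k$. Since $g_1\cdots g_N=1$, we can adjust the last one so that $h_1\cdots h_N=1$. The space
$$\mathcal U=\{(z,t)\in U\times\PP^1:\ t\neq z_k\text{ for all }k\}$$
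is a fibre bundle over the contractible space $U$. Hence the $h_k$ define a flat principal $H$-bundle on $\mathcal U$. Let $P$ be the induced $G$-bundle. The $H$-fixed vector $x_0$ defines a section $x$ of $V_P$, with values in $\Omega$. The pull-back of $\widetilde V_P$ by $x$ is the $\Gamma$-covering with monodromy $w$.

We extend $(P,x)$ across $t=z_k$. Let $i$ be the colour of $g_k$. Choose a holomorphic map $\alpha$ from a small disc to $V$, which meets $S$ transversally at $\alpha(0)\in S_i$ and sends the punctured disc into $\Omega$. On the punctured disc we have two holomorphic $H$-bundles: the pull-back of $G\to\Omega$ by $\alpha$, and the flat bundle with monodromy $h_k$. Topological $H$-bundles on a circle are classified by the conjugacy classes of $\Gamma$, and both bundles correspond to $C_i$. By Grauert's theorem \cite{Grauert} they are holomorphically isomorphic. This gives a trivialization of $P$ on the set $0<|t-z_k|<\epsilon$, in which $x(z,t)=\alpha(t-z_k)$. We glue in the trivial bundle along it.

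We obtain a holomorphic family $(P_z,x_z)_{z\in U}$ on $\PP^1$. The zeros of $f_i(x_z)$ are the points $z_k$ of colour $i$, and they are simple. So $\deg\chi_i(P_z)=n_i$. The flat structure trivializes the family on a neighbourhood $|t|>R_0$ of $\infty$, and it provides the marked point $y_z$.

{\it Second step: completion of the family.} Choose $m$ such that $H^1(\ad P_z(m\infty))=0$ for all $z$ in the compact set $I$. For $a=(a_1,\dots,a_m)\in\mathfrak g^m$, where $\mathfrak g$ is the Lie algebra of $G$, let $P_{z,a}$ be obtained from $P_z$ by regluing along the annulus $R_0<|t|<2R_0$ by means of $\exp(a_1t+\dots+a_mt^m)$. At $a=0$, the Kodaira--Spencer map in the direction of $\mathfrak g^m$ is the connecting map
$$H^0\big(\ad P_z(m\infty)/\ad P_z\big)\longrightarrow H^1(\ad P_z),$$
which is onto for $z\in I$. Let $\cT\subset U\times\mathfrak g^m$ be the open set where the Kodaira--Spencer map is onto. The degrees of the $\chi_i(P_{z,a})$ are constant, so this is a complete family. It contains $I\times\{0\}$, and we put $\ell(z)=((z,0),x_z,y_z)$.
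\end{proof}

\subsection{Proof of Theorem \ref{th-finite}}\hfill

1) By Lemma \ref{lemma-intersection} we must show that $M_v\cdot M'_w=0$ for all $v,w\in\cW$. Put $b=1^2+\dots+N^2$. On $M$ we have $\Re p\leq b$. On the boundary of $I$ we have $\Re p\geq R^2-b$. Choose $R>N$ with $R^2>2b$. Then $I$ contains $M\cap M'$, and $\Re p>b$ on $\partial I$. Take $\cQ$ and $\ell$ as in Lemma \ref{lemma-lift}.

Let $\theta\in H^N(\Hur,\Hur\setminus M_v;\Q)$ be the Thom class of $M_v$, and let $F=h^{-1}(M_v)$. The set $F$ is closed in $\delta^{-1}(M)$, which is closed in $\cQ$ and contained in $\cQ^\circ$. By excision, $h^*\theta$ is therefore a class in $H^N(\cQ,\cQ\setminus F;\Q)$. As $F$ does not meet $\cQ_{>b}$, it restricts to a class in $H^N(\cQ,\cQ_{>b};\Q)$. This group is zero by Proposition \ref{prop-vanishing}. But $\ell$ maps $(I,\partial I)$ into $(\cQ,\cQ_{>b})$, and the value of $\ell^*h^*\theta$ on the fundamental class of $I$ is $\pm\,M_v\cdot M'_w$. So this number is zero.

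2) Take a word of length at least $|\Gamma|(d+1)$. Among its initial segments, including the empty one, at least $d+2$ have the same product. Between the first and the last of them lies a subword of product $1$ and of length at least $d+1$. This subword is zero by 1), hence so is the word.

3) The top component of a finite dimensional Nichols algebra is one dimensional (see \cite{HS}). It is graded by the product in $\Gamma$ and stable under conjugation. So it is spanned by a word whose product is central, hence equal to $1$, and 1) applies. \qed

\begin{example}\label{ex-three}
Consider the spaces of binary cubic forms, of pairs of ternary quadratic forms, and of quadruples of alternating forms in five variables. Let $G$ be the image in $GL(V)$ of $GL(2)$, $GL(2)\times GL(3)$, $GL(4)\times GL(5)$ respectively. Then $\Gamma=\Sy_3,\Sy_4,\Sy_5$. The unique fundamental relative invariant is the discriminant of the associated algebra, so the meridians are the transpositions (\cite{WY}, \cite{Bhargava}). Theorem \ref{th-finite} shows, without any computation in $\B$, that the Nichols algebra of the transpositions is finite dimensional, with top degree at most $4$, $12$, $40$. These are the actual top degrees, so the bound in 3) is sharp.
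\end{example}

\section{Decomposition and classification of the monodromy}

\subsection{The diagram of a PV}

\begin{definition}
The diagram of $(G,V)$ is the graph $\Delta$ with vertices $1,\dots,r$, in which $i\neq j$ are joined if some element of $\cC_i$ does not commute with some element of $\cC_j$. For a connected component $J$ of $\Delta$, we denote by $\pi_J$ the subgroup of $\pi$ generated by the $\cC_i$, $i\in J$.
\end{definition}

The subgroups $\pi_J$ commute with each other and generate $\pi$. Hence $\cC_i$ is a single conjugacy class of $\pi_J$ for $i\in J$, and
$$\pi/Z(\pi)=\prod_J\pi_J/Z(\pi_J).$$

\begin{theorem}\label{th-decomposition}
Let $(G,V)$ be a reductive $PV$. Each connected component $J$ of its diagram is of one of the following types.

{\rm a)} $J$ is a single vertex. Then either $\pi_J\simeq\Z$, or $\pi_J/Z(\pi_J)$ is isomorphic to $\Sy_3$, $\Sy_4$ or $\Sy_5$.

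{\rm b)} $J$ is a Dynkin diagram of type $A$, $D$ or $E$ with at least two vertices. There is a central element $\varepsilon$ of order $2$ such that $\cC_i=\{\gamma_i,\varepsilon\gamma_i\}$ for all $i\in J$. One has $\gamma_i\gamma_j=\varepsilon\gamma_j\gamma_i$ if $i$ and $j$ are joined, and $\gamma_i\gamma_j=\gamma_j\gamma_i$ otherwise.

{\rm c)} $J$ has two vertices, whose classes have $3$ and $2$ elements. Then $\pi_J/Z(\pi_J)\simeq\Sy_3$, and the two classes map onto the transpositions and the $3$-cycles.
\end{theorem}

The proof is given in the next two sections.

\subsection{Isolated vertices}

\begin{lemma}\label{lemma-irreducible}
Let $(G,V)$ be an irreducible reductive $PV$ with a non constant relative invariant. Then either $\pi$ is cyclic, or $\pi/Z(\pi)$ is isomorphic to $\Sy_3$, $\Sy_4$ or $\Sy_5$.
\end{lemma}

\begin{proof}
Replace $G$ by its image in $GL(V)$. Here $r=1$, so $\pi/[\pi,\pi]=\Z$. If $\Gamma$ is nilpotent, then so is its central extension $\pi$, and $\pi$ is cyclic. It is therefore enough to show that $\Gamma$ is nilpotent or one of $\Sy_3,\Sy_4,\Sy_5$. Castling transformations do not change $H$ \cite[\S2]{SK}. So we may suppose that the $PV$ is reduced, and use the tables of \cite[\S7]{SK}.

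Suppose that it is regular and of parabolic type. Then the grading element and a generic element belong to an $\mathfrak{sl}_2$-triple \cite{Rub-book}. So $\Gamma$ is a quotient of the component group of the centralizer of a nilpotent element in a simple adjoint group. That group is an elementary abelian $2$-group or one of $\Sy_3,\Sy_4,\Sy_5$, and it is a $2$-group in the classical types \cite[\S6.1, \S8.4]{CM}.

The other regular spaces of the tables are the trivial $PV$'s, and those involving $Spin(7)$, $Spin(9)$, $Spin(11)$ or $G_2$. Each has the same open orbit as a $PV$ of parabolic type in a classical Lie algebra, or as the half-spin representation of $GL(1)\times Spin(12)$. In this last case the component group has order $2$. So $\pi$ is nilpotent in all these cases, and hence so is $\Gamma$.

There remains one non regular family with a relative invariant, namely $Sp(2m)\times SO(3)\times GL(1)$ acting on the $2m\times3$ matrices, $m\geq2$. By Witt's theorem, $H$ maps onto the stabilizer in $SO(3)\times GL(1)$ of a generic alternating form on $\C^3$. This stabilizer has four components. The kernel is the subgroup of $Sp(2m)$ fixing three independent vectors, which is connected. So $\Gamma$ is a $2$-group.
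\end{proof}

\begin{lemma}\label{lemma-devissage}
Let a connected linear algebraic group $K$ act by affine transformations on an affine space $E$, with an open orbit $O$. Suppose that $E\setminus O$ contains a hypersurface. Then $\pi_1(O)$ has a subnormal subgroup which is generated by a non empty set of meridians, and which is a quotient of one of the groups $\pi$ of Lemma \ref{lemma-irreducible}.
\end{lemma}

\begin{proof}
We use induction on $\dim E$. Let $W$ be a maximal proper submodule of the space of translations of $E$, and let $E_1=E/W$. The image $O_1$ of $O$ is the open orbit in $E_1$. Take $e\in O_1$, and let $E_2\subset E$ be the fibre over $e$. Then $O\to O_1$ is a homogeneous fibre bundle. Its fibre $O_2=O\cap E_2$ is connected, so it is the open orbit of $K_e^\circ$ in $E_2$. The image of $\pi_1(O_2)$ in $\pi_1(O)$ is normal. Since the inverse image of $O_1$ in $E$ is $K\times_{K_e}E_2$, meridians of $O_2$ are meridians of $O$.

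If $E_2\setminus O_2$ contains a hypersurface, we apply the induction hypothesis to $(K_e^\circ,E_2)$.

Otherwise $O_2$ is simply connected, and $\pi_1(O)=\pi_1(O_1)$. This group is not trivial, so $E_1\setminus O_1$ contains a hypersurface. The unipotent radical of $K$ acts trivially on the irreducible module of translations of $E_1$. So it acts on $E_1$ by translations, and these form a submodule. This submodule is zero, because $O_1\neq E_1$. Hence $K$ acts on $E_1$ through its reductive quotient, and it has a fixed point. Thus $E_1$ is an irreducible reductive $PV$ with a non constant relative invariant, and $\pi_1(O)$ itself is the required subgroup.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-decomposition} for $J=\{i\}$]
Let $V'$ be the complement in $V$ of the $S_j$, $j\neq i$. It is a smooth affine $G$-variety whose invariant functions are constant. By Luna's theorem \cite[III.1]{Luna}, it is a homogeneous vector bundle $G\times_LE$. So $\Omega$ is a fibre bundle over $G/L$, whose fibre $O=\Omega\cap E$ is the open orbit of $L^\circ$ in $E$. The image of $\pi_1(O)$ in $\pi$ is normal. The hypersurfaces in $E\setminus O$ are the components of the non empty set $S_i\cap E$, and their meridians belong to $\cC_i$.

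By Lemma \ref{lemma-devissage}, $\pi$ has a subnormal subgroup $\pi'$, generated by a non empty subset of $\cC_i$, which is a quotient of a group of Lemma \ref{lemma-irreducible}. In particular $\pi'$ is subnormal in $\pi_J$. But $\cC_i$ is a conjugacy class of $\pi_J$ which generates it, so no proper normal subgroup of $\pi_J$ meets $\cC_i$. Hence $\pi'=\pi_J$.

It follows that $\pi_J$ is a central extension of a quotient of $\Sy_3$, $\Sy_4$ or $\Sy_5$. If this quotient is cyclic, then $\pi_J$ is abelian and generated by a single meridian, so $\pi_J\simeq\Z$. Otherwise the quotient is $\Sy_3$, $\Sy_4$ or $\Sy_5$. Its center is trivial, so it equals $\pi_J/Z(\pi_J)$.
\end{proof}

\subsection{Components with several vertices}
For $m\geq2$, let $\Gamma_m$ be the group with generators $a,b,\nu$ and relations
$$ba=\nu ab,\qquad \nu a=a\nu^{-1},\qquad \nu b=b\nu,\qquad \nu^m=1 .$$
We need the following part of the classification of Heckenberger and Vendramin.

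\begin{theorem}[\cite{HV1}, Theorem 2.1; \cite{HV2}, Theorem 2.5]\label{th-HV}
Let $M_1,\dots,M_k$, $k\geq2$, be finite dimensional simple complex Yetter--Drinfeld modules over a non abelian group $\Lambda$ generated by their supports. Join $i\neq j$ when the square of the braiding is not the identity on $M_i\otimes M_j$. Suppose that this graph is connected, that each support has at least two elements, and that the Nichols algebra of $\bigoplus M_i$ is finite dimensional.

{\rm 1)} If $k\geq3$, each support has two elements, and the graph is a Dynkin diagram of type $A$, $D$ or $E$.

{\rm 2)} If $k=2$, then $\Lambda$ is a quotient of $\Gamma_m$, with $m=2$, $3$ or $4$, and the supports have $m$ and $2$ elements. If $m=4$, the module whose support has two elements is induced from a character $\rho$ of a centralizer such that $\rho(\nu)^2=-1$.
\end{theorem}

The other entries in the lists of \cite{HV1} and \cite{HV2} either have a support with one element or require positive characteristic.

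\begin{proof}[Proof of Theorem \ref{th-decomposition} for $|J|\geq2$]
Let $\operatorname{s}:\pi\to\{\pm1\}$ be the character which sends every meridian to $-1$. For $i\in J$, let $M_i$ be the vector space with basis $\cC_i$, on which $g\in\pi_J$ acts by $\gamma\mapsto\operatorname{s}(g)\,g\gamma g^{-1}$. This is the simple Yetter--Drinfeld module over $\pi_J$ induced from the restriction of $\operatorname{s}$ to the centralizer of a meridian. The braiding of $\bigoplus M_i$ is $\gamma\otimes\gamma'\mapsto-\gamma\gamma'\gamma^{-1}\otimes\gamma$. Its square fixes $\gamma\otimes\gamma'$ if and only if $\gamma$ and $\gamma'$ commute. So the graph of Theorem \ref{th-HV} is $J$.

By Lemma \ref{lemma-central} we may suppose that the maps $\cC_i\to C_i$ are bijective. The Nichols algebra of $\bigoplus M_i$ is then a subalgebra of $\B$, and it is finite dimensional by Theorem \ref{th-finite}. No $\cC_i$ is reduced to one element, since that element would be central and $i$ would be isolated. So Theorem \ref{th-HV} applies.

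The case $m=4$ is impossible, because $\nu$ is a commutator and hence $\operatorname{s}(\nu)=1$. If $m=3$, then $\pi_J$ is a non abelian quotient of $\Gamma_3$. Since $\Gamma_3/Z(\Gamma_3)\simeq\Sy_3$, we are in case c).

In all the other cases, $J$ is of type $A$, $D$ or $E$, and each class has two elements. Write $\cC_i=\{\gamma_i,\varepsilon_i\gamma_i\}$. The group $\pi_J$ acts on $\cC_i$ through a character of order $2$. So if $i$ and $j$ are joined, $\gamma_j$ exchanges the two elements of $\cC_i$, and $\gamma_i$ those of $\cC_j$. This gives
$$\varepsilon_i=\gamma_j\gamma_i\gamma_j^{-1}\gamma_i^{-1}=\varepsilon_j^{-1},\qquad\gamma_j\varepsilon_i\gamma_j^{-1}=\varepsilon_i^{-1}.$$
But $\gamma_j$ fixes both elements of $\cC_j$, so it commutes with $\varepsilon_j$. Hence $\varepsilon_i=\varepsilon_i^{-1}=\varepsilon_j$. As $J$ is connected, all the $\varepsilon_i$ are equal to one element $\varepsilon$ of order $2$, which commutes with every $\gamma_i$. We are in case b).
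\end{proof}

\subsection{The component groups}
We first realize the types of Theorem \ref{th-decomposition}. Type a) is given by the one dimensional $PV$ and by Example \ref{ex-three}.

\begin{example}\label{ex-chain}
Let $n\geq2$, and consider the descending chains of F.~Sato \cite[Example 3.2.3]{Rub}, with the spin group:
$$G=Spin(n+1)\times GL(n)\times\dots\times GL(1),\qquad V=\bigoplus_{k=1}^nM(k+1,k).$$
A generic point defines a flag $F_1\subset\dots\subset F_n\subset\C^{n+1}$ of non degenerate subspaces, and $f_k$ is a Gram determinant of $F_k$. The group $H=\Gamma$ is the inverse image in $Spin(n+1)$ of the diagonal subgroup of $SO(n+1)$.

Let $e_1,\dots,e_{n+1}$ be an orthonormal basis adapted to the flag. To turn around $S_k$, one moves the line $F_k/F_{k-1}$ around an isotropic line of the plane $F_{k+1}/F_{k-1}$. This is a half-turn in that plane, so the monodromy is $\pm e_ke_{k+1}$ in the Clifford algebra. Two of these elements anticommute if their indices are consecutive, and commute otherwise. Since $\pi_1(G)$ injects into $\pi/[\pi,\pi]$, the group $[\pi,\pi]$ injects into $\Gamma$. Hence the diagram is $A_n$. For $n=2$, $\Gamma$ is the quaternion group, and $\Gamma/Z(\Gamma)=(\Z/2)^2$.
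\end{example}

\begin{example}\label{ex-E8}
Let $G=GL(2)\times GL(3)\times GL(4)$ act on the pairs $(A,v)$, where $A$ is a $2\times3$ matrix of linear forms on $\C^4$ and $v\in\C^4$. This $PV$ is of parabolic type in $E_8$. For generic $A$, the locus where $A$ has rank one is a twisted cubic, which identifies $v$ with a binary cubic form. The group $\Gamma=\Sy_3$ permutes the roots of this form. There are two fundamental relative invariants. The first depends only on $A$. The second vanishes when two roots coincide, and its meridian is a transposition. Now take
$$A_\epsilon=\begin{pmatrix}x_0&x_1&\epsilon x_2\\ x_1&x_2&x_3\end{pmatrix}.$$
The pencil $A_0$ is the sum of Kronecker blocks of sizes $2\times3$ and $1\times1$, so its orbit has codimension one. The twisted cubic of $A_\epsilon$ is $(s^3,s^2u,su^2,\epsilon u^3)$, and the form attached to $v$ is
$$v_0X^3+3v_1X^2Y+3v_2XY^2+\epsilon^{-1}v_3Y^3 .$$
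For generic $v$, its roots are permuted cyclically when $\epsilon$ turns around $0$. So the meridian of the first invariant is a $3$-cycle, and the diagram is of type c).
\end{example}

\begin{theorem}\label{th-gamma}
A finite group is isomorphic to $\Gamma/Z(\Gamma)$ for some reductive $PV$ if and only if it is of the form
$$(\Z/2)^{2a}\times\Sy_3^{\,b}\times\Sy_4^{\,c}\times\Sy_5^{\,e},\qquad a,b,c,e\geq0.$$
\end{theorem}

\begin{proof}
The images $\Gamma(J)$ of the $\pi_J$ commute with each other and generate $\Gamma$. So $\Gamma/Z(\Gamma)$ is the direct product of the groups $\Gamma(J)/Z(\Gamma(J))$. By Lemma \ref{lemma-central}, $\Gamma(J)$ is the quotient of $\pi_J$ by a central subgroup. In cases a) and c) of Theorem \ref{th-decomposition}, the group $\pi_J/Z(\pi_J)$ has trivial center, so it equals $\Gamma(J)/Z(\Gamma(J))$. In case b), the commutator subgroup of $\Gamma(J)$ is central of order at most $2$. Then $\Gamma(J)/Z(\Gamma(J))$ is a vector space over $\Z/2$, on which the commutator defines a non degenerate alternating form. Its dimension is therefore even.

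Conversely, take direct products of the three spaces of Example \ref{ex-three} and of the space of Example \ref{ex-chain} with $n=2$.
\end{proof}

\begin{cor}
Let $(G,V)$ be a reductive $PV$. Every quotient of $\Gamma$ with trivial center is a direct product of copies of $\Sy_3$, $\Sy_4$ and $\Sy_5$.
\end{cor}

\begin{proof}
Such a group is a quotient of $\Gamma/Z(\Gamma)$. It is generated by the images of the factors in Theorem \ref{th-gamma}, and these images commute with each other. So each of them has trivial center, and their product is direct. Each image is then trivial or one of $\Sy_3,\Sy_4,\Sy_5$.
\end{proof}

The last example shows that the reductivity of $G$ cannot be dropped.

\begin{example}\label{ex-dihedral}
Let $k\geq2$, and let $V$ be the space of pairs $(q,\varphi)$ of binary forms of degrees $2$ and $k$. Let $GL(2)$ act naturally, and let $GL(1)$ multiply $\varphi$. Let the additive group of forms $\psi$ of degree $k-2$ act by $(q,\varphi)\mapsto(q,\varphi+q\psi)$. We obtain a connected group of dimension $k+4=\dim V$. The isotropy subgroup of $(XY,X^k+Y^k)$ is dihedral of order $4k$. So this is a $PV$, and $\Gamma/Z(\Gamma)$ is dihedral of order $2k$. By Theorem \ref{th-gamma}, this group comes from a reductive $PV$ only for $k=2$ and $k=3$.
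\end{example}

\begin{rem}
We do not know whether components of type $D$ or $E$ occur. The corresponding Nichols algebras are finite dimensional \cite{HV2}, so finite dimensionality alone cannot exclude them.
\end{rem}

\medskip
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|l|}
\hline
\multicolumn{3}{|c|}{Table 1: connected components of the diagram of a reductive $PV$}\\
\hline
Component $J$ & $\pi_J/Z(\pi_J)$ & Example\\
\hline
one vertex & $1$ & $(GL(1),\C)$\\
one vertex & $\Sy_3$, $\Sy_4$, $\Sy_5$ & Example \ref{ex-three}\\
$A_n$, $n\geq2$ & $(\Z/2)^{2\lfloor n/2\rfloor}$ & Example \ref{ex-chain}\\
$D_n$, $E_6$, $E_7$, $E_8$ & elementary abelian $2$-group & none known\\
two vertices, type c) & $\Sy_3$ & Example \ref{ex-E8}\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{AAHLRV} N. Andruskiewitsch, I. Angiono, I. Heckenberger, S. Lentner, C. Reiher, L. Vendramin, {\it Higher Fomin--Kirillov algebras are infinite-dimensional}, arXiv:2610.10144.

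\bibitem{Bhargava} M. Bhargava, {\it Higher composition laws III, IV}, Ann. of Math. 159 (2004), 1329--1360, and 167 (2008), 53--94.

\bibitem{BGM} D. Burde, W. Globke, A. Minchenko, {\it \'Etale representations for reductive algebraic groups with factors $Sp_n$ or $SO_n$}, Transform. Groups 24 (2019).

\bibitem{Chang} K. Chang, {\it Hurwitz spaces, Nichols algebras, and Igusa zeta functions}, arXiv:2306.10446.

\bibitem{CKM} I. Ciocan-Fontanine, B. Kim, D. Maulik, {\it Stable quasimaps to GIT quotients}, J. Geom. Phys. 75 (2014), 17--47.

\bibitem{CH} R. Cluckers, A. Herremans, {\it The fundamental theorem of prehomogeneous vector spaces modulo $p^m$}, with an appendix by F. Sato, arXiv:math/0408139.

\bibitem{CM} D. Collingwood, W. McGovern, {\it Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem{ETW} J. Ellenberg, T. Tran, C. Westerland, {\it Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.

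\bibitem{FK} S. Fomin, A. N. Kirillov, {\it Quadratic algebras, Dunkl elements, and Schubert calculus}, Progr. Math. 172, Birkh\"auser, 1999, 147--182.

\bibitem{Grauert} H. Grauert, {\it Analytische Faserungen \"uber holomorph-vollst\"andigen R\"aumen}, Math. Ann. 135 (1958), 263--273.

\bibitem{HS} I. Heckenberger, H.-J. Schneider, {\it Hopf algebras and root systems}, Math. Surveys Monogr. 247, Amer. Math. Soc., 2020.

\bibitem{HV1} I. Heckenberger, L. Vendramin, {\it The classification of Nichols algebras over groups with finite root system of rank two}, J. Eur. Math. Soc. 19 (2017); arXiv:1311.2881.

\bibitem{HV2} I. Heckenberger, L. Vendramin, {\it A classification of Nichols algebras of semisimple Yetter--Drinfeld modules over non-abelian groups}, J. Eur. Math. Soc. 19 (2017); arXiv:1412.0857.

\bibitem{KS} M. Kapranov, V. Schechtman, {\it Shuffle algebras and perverse sheaves}, Pure Appl. Math. Q. 16 (2020).

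\bibitem{Kimura} T. Kimura, {\it Introduction to prehomogeneous vector spaces}, Transl. Math. Monogr. 215, Amer. Math. Soc., 2003.

\bibitem{Luna} D. Luna, {\it Slices \'etales}, M\'em. Soc. Math. France 33 (1973), 81--105.

\bibitem{Rub-book} H. Rubenthaler, {\it Alg\`ebres de Lie et espaces pr\'ehomog\`enes}, Hermann, 1992.

\bibitem{Rub} H. Rubenthaler, {\it Decomposition of reductive regular prehomogeneous vector spaces}, Ann. Inst. Fourier 61 (2011); arXiv:1003.5074.

\bibitem{Saito} H. Saito, {\it Explicit form of the zeta functions of prehomogeneous vector spaces}, Math. Ann. 315 (1999), 587--615.

\bibitem{SK} M. Sato, T. Kimura, {\it A classification of irreducible prehomogeneous vector spaces and their relative invariants}, Nagoya Math. J. 65 (1977), 1--155.

\bibitem{SV} V. Schechtman, A. Varchenko, {\it Quantum groups and homology of local systems}, in: Algebraic geometry and analytic geometry (Tokyo, 1990), Springer, 1991, 182--197.

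\bibitem{Ven} L. Vendramin, {\it Fomin--Kirillov algebras}, arXiv:1210.5423.

\bibitem{WY} D. J. Wright, A. Yukie, {\it Prehomogeneous vector spaces and field extensions}, Invent. Math. 110 (1992), 283--314.

\end{thebibliography}

\end{document}
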